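\documentclass{amsart}
\usepackage{geometry,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}

\title[Cubic NLS with a long-range potential]{Decay and modified scattering for cubic Schr\"odinger equations with a long-range potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sharp time-decay and modified scattering are proved for small solutions of the one-dimensional cubic Schr\"odinger equation with a slowly decaying potential. The potential is smooth, has no bound states, and has repulsive tails of size $|x|^{-\mu}$, where $\mu\in(0,2)$ is arbitrary. Repulsive Coulomb tails are included. The estimates are uniform as the potential is scaled to zero, a limit in which a threshold resonance appears, and they show the time scale on which local decay improves. To our knowledge, earlier work on this initial-value problem requires at least inverse-square decay, and for long-range potentials only the final-state problem had been solved.
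\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We consider small solutions of the cubic Schr\"odinger equation on the line, in a potential which decays slowly, for instance at the Coulomb rate. The initial-value problem is
\begin{equation}\label{eq:nls}
i\partial_tu=H_hu+\lambda|u|^2u,\qquad u(0)=u_0\in\Sigma,\qquad H_h=-\partial_x^2+h^2V(hx).
\end{equation}
Here $\lambda=\pm1$, $h\in[0,1]$, and $\|f\|_\Sigma=\|f\|_{H^1}+\|xf\|_{L^2}$. We write $H=H_1$. The potential $V$ is real and smooth, and for some $\mu\in(0,2)$ and $c,R_0>0$ it satisfies:
\begin{itemize}
\item[(V1)] $|V^{(j)}(x)|\le C_j\jb{x}^{-\mu-j}$ for all $j\ge0$;
\item[(V2)] $-xV'(x)\ge c|x|^{-\mu}$ for $|x|\ge R_0$;
\item[(V3)] $H$ has no eigenvalue in $(-\infty,0]$.
\end{itemize}
Condition (V3) is automatic if $V\ge0$. The basic examples are $V=Z\jb{x}^{-\mu}$ with $Z>0$. No smallness is imposed, and $V$ may have wells inside $[-R_0,R_0]$.

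It is standard \cite{Ca} that \eqref{eq:nls} has a unique solution $u\in C(\R;\Sigma)$. This solution is bounded in $H^1$ and satisfies $\|xu(t)\|_{L^2}=O(\jb{t})$.

{\it Our aim is to find the large-time behavior of all small solutions of \eqref{eq:nls}, with bounds which remain valid as $h\to0$.}

The limit $h\to0$ is singular. The operator $H_0=-\partial_x^2$ has a threshold resonance, whereas for $h>0$ the tails of the potential keep low energy waves far from the origin. The main theorem covers both regimes. Set
\[
\beta=\frac{\mu}{4+2\mu}.
\]

\begin{theorem}\label{thm:main}
Assume (V1)--(V3), and let $0<\delta<\beta$. There are $\eps_0,C>0$, depending only on $V$ and $\delta$, with the following property. If $h\in[0,1]$ and $\|u_0\|_\Sigma=\eps\le\eps_0$, then for all $t\ge0$
\begin{align}
\|u(t)\|_{L^\infty}&\le\frac{C\eps}{\jb{t}^{1/2}},\label{eq:decay}\\
\|\jb{hx}^{-1/2}u(t)\|_{L^\infty}&\le\frac{C\eps}{\jb{t}^{1/2}}\,\frac1{(1+h^2t)^{1/2-\delta}}.\label{eq:local}
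\end{align}
\end{theorem}

Thus the free decay rate holds for every $h$, and \eqref{eq:local} improves on it locally once $t\gg h^{-2}$. The second theorem describes the solution on that time scale.

\begin{theorem}\label{thm:scat}
In the setting of Theorem \ref{thm:main}, let $\Psi(t,x)$ be the real phase \eqref{eq:phases}, which depends only on $V$ and $\delta$. For $h\in(0,1]$ there is $W\in L^2\cap L^\infty$ such that, for $t\ge h^{-2}$,
\begin{equation}\label{eq:asym}
u(t,x)=\frac1{\sqrt t}\,W\Big(\frac xt\Big)\exp\Big(i\Psi(h^2t,hx)-i\lambda\Big|W\Big(\frac xt\Big)\Big|^2\log(h^2t)\Big)+\mathcal R(t,x),
\end{equation}
where
\[
\|\mathcal R(t)\|_{L^\infty}\le C\eps\,t^{-1/2}(h^2t)^{\delta-\beta},\qquad \lim_{t\to\infty}\|\mathcal R(t)\|_{L^2}=0 .
\]
The profile vanishes at zero velocity:
\begin{equation}\label{eq:W}
|W(v)|\le C\eps\,\min\big(1,|v|/h\big)^{(1-\delta/\beta)/\mu}.
\end{equation}
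\end{theorem}

\begin{remark}[The Coulomb case]\label{rem:coulomb}
Let $h=1$ and $V=Z\jb{x}^{-1}$ with $Z>0$. After a change in the phase of $W$, formula \eqref{eq:asym} becomes
\[
u(t,x)=\frac1{\sqrt t}\,W\Big(\frac xt\Big)\exp\Big(\frac{ix^2}{4t}-i\Big(\frac{Zt}{|x|}+\lambda\Big|W\Big(\frac xt\Big)\Big|^2\Big)\log t\Big)+o_{L^2}(1);
\]
see Section \ref{sec:scatproof}. The linear and nonlinear logarithmic corrections add.
\end{remark}

\begin{remark}[Sharpness]
By Theorem \ref{thm:scat} and conservation of mass, $\|W\|_{L^2}=\|u_0\|_{L^2}$. Hence the rate in \eqref{eq:decay} is attained by every nonzero small solution. For $h=1$, the local rate $t^{-1+\delta}$ is within $t^\delta$ of the best bound possible for the linear flow on $\Sigma$, because $\|e^{itH}f\|_\Sigma\lesssim\jb{t}\|f\|_\Sigma$. The sign in (V2) cannot be reversed, since attractive tails of this size create infinitely many bound states.
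\end{remark}

\begin{remark}[Relation to previous results for the cubic equation]
For $V=0$, modified scattering was established by Ozawa \cite{Oz}, Hayashi and Naumkin \cite{HN}, Deift and Zhou \cite{DZ}, and Ifrim and Tataru \cite{IT}, among others. The initial-value problem with a localized potential was treated in \cite{Nau,De,GPR,MMS,CP1}; for non-generic potentials see \cite{CP2,Pol}. Stewart \cite{St} lowered the decay assumption to $\jb{x}^{2+}V\in L^1$. Krieger, Schlag and Widmayer \cite{KrSW} then treated repulsive inverse-square potentials.

For long-range potentials, Kawamoto and Mizutani \cite{KM1,KM2} constructed solutions with a prescribed asymptotic profile. Such a construction does not decide whether a given small initial condition disperses. Theorems \ref{thm:main} and \ref{thm:scat} answer this question for repulsive tails, at every power rate slower than $|x|^{-2}$.
\end{remark}

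\subsection{Motivation; threshold transitions for linear equations}
The form of \eqref{eq:local} is modeled on the work of Kraisler, Sagiv and Weinstein \cite{KSW} on linear Dirac equations with a domain wall of size $\tau$. They bound the local decay by $\jb{t}^{-1/2}(1+\sin^2(\tau/2)\,t)^{-1}$, uniformly through the threshold resonance at $\tau=0$. Three elements of their argument have counterparts here; we borrow the first for Proposition \ref{prop:localdecay} and the third for the uniformity in $h$.
\begin{enumerate}
\item The spectral density is a transmission factor times a product of Jost solutions. When this factor vanishes at the threshold, one can integrate by parts in Stone's formula without a boundary term.
\item The spectrum is cut at a wave number which shrinks with time. Their cut is at $t^{-1/2}$, and ours is at $t^{-\mu/(2+\mu)}$.
\item An estimate which is independent of the parameter is combined with a stronger one which depends on it.
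\end{enumerate}

The low energy behavior of linear operators with slowly decaying positive potentials is due to Yafaev \cite{Y2} and Nakamura \cite{Nak}. Section \ref{sec:scattering} and Lemma \ref{lem:elliptic} are one-dimensional versions of their results, which we prove in the form we need. Position-space phases in long-range scattering go back to \cite{Y1,DG}, and observables built from an eikonal phase appear in \cite{HS}. Our energy is a modification of the pseudo-conformal energy of Ginibre and Velo \cite{GV}, and the last step uses the wave packets of \cite{IT}. The main new ingredient is the linear estimate of Theorem \ref{thm:linear}.

\subsection{Open questions and future directions}
\begin{enumerate}
\item We do not know whether \eqref{eq:local} holds with $\delta=0$.
\item Our proof does not cover potentials with different limits at $\pm\infty$. The flux through the step would have to be controlled by a stronger form of \eqref{eq:coredecay}.
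\end{enumerate}

\subsection{Notation and conventions}\label{sec:notation}
\begin{enumerate}
\item $\|\cdot\|$ is the $L^2(\R)$ norm, $\jb{x}=\sqrt{1+x^2}$, and $\rho=\jb{x}^{-\mu/2}$. Implicit constants never depend on $h$, $\eps$ or time.
\item We set
\[
M=\frac2\mu>1,\qquad n=\lceil M\rceil,\qquad \theta=\frac2{2+\mu},\qquad X=X(t)=t^\theta,\qquad \kappa=\kappa(t)=\frac Xt .
\]
For $t\ge1$ these satisfy
\begin{equation}\label{eq:scales}
X^{-\mu}=\kappa^2,\qquad \kappa^{-M}=X,\qquad \kappa X\ge1,\qquad \kappa^{1/2}=t^{-\beta}.
\end{equation}
\item By (V1) and (V2), $V\approx|x|^{-\mu}$ for $|x|\ge R_0$. We enlarge $R_0\ge1$ so that $V\ge4x^{-2}$ there.
\item After doubling $R_0$, there is a smooth $U>0$ with $xU'\le0$ on $\R$ and $U=V$ outside $I=[-R_0,R_0]$. Indeed, take $U=\chi\max V+(1-\chi)V$ with a cutoff satisfying $x\chi'\le0$. The potential $U$ also satisfies (V1)--(V3).
\end{enumerate}

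\subsection{Structure of the article}
Section \ref{sec:strategy} outlines the argument. Section \ref{sec:scattering} treats the Jost solutions and the spectral measure. Section \ref{sec:norm} introduces a phase and a norm adapted to $V$, and Section \ref{sec:linear} propagates this norm under the linear flow. Both theorems are proved in Section \ref{sec:main}. Two technical lemmas are proved in the appendices.

\section{Strategy of the proof of Theorem \ref{thm:main}}\label{sec:strategy}

For $V=0$, decay follows from slow growth of $\|(x+2it\partial_x)u\|$. This approach works for \eqref{eq:nls} up to time $h^{-2}$. After rescaling, it remains to treat $h=1$ and $t\ge1$, without any smallness of the mass.

At that stage the potential has two effects. It bends the outgoing rays, and it empties the region $|x|\lesssim X(t)$, where $V(x)$ exceeds the kinetic energy $(x/2t)^2$. We therefore use a norm
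\[
N_t(f)=t\|(\partial_x-iS_x)f\|+\|mf\|,
\]
where $S$ approximately solves the eikonal equation and the weight $m$ is large at small velocities. Any norm of this form satisfies
\begin{equation}\label{eq:algebra}
N_t(|f|^2f)\le3\|f\|_{L^\infty}^2N_t(f),
\end{equation}
as one sees by writing $f=e^{iS}g$. The task is to show that the linear flow increases $N_t$ by at most a small power of time. This is done as follows.
\begin{itemize}
\item An energy identity controls the growth of $N_t^2$ up to two errors. One lives on $|x|\lesssim X(t)$ and the other on $I$.
\item The first error is split at a large multiple of the wave number $\kappa(t)$. Its high energy part is a small multiple of $N_t^2$. Its low energy part is controlled by the initial norm, because functions of $H$ commute with the flow.
\item The second error has a good sign for the potential $U$. For $V$, it is controlled by comparison with $U$ and by the local decay of Proposition \ref{prop:localdecay}.
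\end{itemize}

\section{Scattering theory}\label{sec:scattering}

\subsection{Jost solutions and the resolvent kernel}
Let $E=k^2$ with $k>0$. Put $x_1=\max(R_0,C_1k^{-M})$, with $C_1$ so large that $V\le E/2$ for $|x|\ge x_1$. Note that $kx_1\gtrsim1$. The point $x_1$ is held fixed when we differentiate in $E$.

\begin{lemma}\label{lem:jost}
There is a solution $f_+$ of $Hf=Ef$ with $\im(\overline{f_+}f_+')=1$ which is the boundary value, from $\im E>0$, of a solution decaying at $+\infty$. At $x=x_1$ it satisfies
\begin{equation}\label{eq:jost}
k|f_+|+|f_+'|\lesssim k^{1/2},\qquad k|\partial_Ef_+|+|\partial_Ef_+'|\lesssim k^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $x\ge x_1$ let $p=\sqrt{E-V}$ and $q=p^{-1/2}(p^{-1/2})''$. The Liouville--Green ansatz $f_+=p^{-1/2}\exp(i\int_{x_1}^xp)\,a$ leads to the Volterra equation
\[
a(x)=1-\frac1{2i}\int_x^\infty\big(e^{2i\int_x^yp}-1\big)q(y)a(y)\,dy .
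\]
We have $|q|+k^2|\partial_Eq|\lesssim k^{-3}y^{-\mu-2}$ and $x_1^{-\mu}\lesssim k^2$. Hence
\[
\int_{x_1}^\infty|q|\,dy\lesssim1,\qquad \int_{x_1}^\infty\Big(\frac yk|q|+|\partial_Eq|\Big)dy\lesssim k^{-2}.
\]
Iteration gives $|a|+k^{-1}|a'|\lesssim1$ and $|\partial_Ea|+k^{-1}|\partial_Ea'|\lesssim k^{-2}$, which proves \eqref{eq:jost}. The flux $\im(\overline{f_+}f_+')$ is constant and tends to $1$ at $+\infty$. For $E$ near $k^2$ with $\im E\ge0$ we have $\im p\ge0$. The same iteration therefore converges, continuously in $E$, and gives a decaying solution if $\im E>0$.
\end{proof}

Define $f_-$ in the same way at $-\infty$, so that $\im(\overline{f_-}f_-')=-1$. Neither solution vanishes anywhere, and
\begin{equation}\label{eq:wronsk}
|f_-'f_+-f_-f_+'|\ge|f_+f_-|\big(|f_+|^{-2}+|f_-|^{-2}\big)\ge2 .
\end{equation}
Set
\[
g_\pm=\frac{f_\pm}{f_\pm(\pm R_0)},\qquad \mathcal T_\pm=|f_\pm(\pm R_0)|^{-2},\qquad \mathcal W=g_-'g_+-g_-g_+' .
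\]
These quantities do not depend on the choice of $x_1$. The \emph{transmission factor} $\mathcal T_\pm$ is the flux carried to $\pm\infty$ by a wave of unit amplitude at $\pm R_0$. For $x\le y$, the kernel of $(H-E-i0)^{-1}$ is
\[
G(x,y;E)=G(y,x;E)=g_-(x)g_+(y)/\mathcal W .
\]
Green's identity for the pair $G(\cdot,x)$, $\overline{G(\cdot,y)}$ on a large interval gives the jump formula
\begin{equation}\label{eq:jump}
\im G(x,y;E)=\frac{\mathcal T_+\,g_-(x)\overline{g_-(y)}+\mathcal T_-\,g_+(x)\overline{g_+(y)}}{|\mathcal W|^2}.
\end{equation}

\subsection{Transmission near the threshold}

\begin{lemma}\label{lem:tunnel}
As $k\to0$, we have $\mathcal T_\pm=O(k^j)$ for every $j$. Uniformly on $I$, the functions $g_\pm$ and $g_\pm'$ are Lipschitz in $E$ for small $E>0$. The limit of $\mathcal W$ at $E=0$ is nonzero.
\end{lemma}

\begin{proof}
Write $f=f_+$ and $g=g_+$; the other side is the same. Define $R_0<x_2<x_0<x_1$ by $V(x_2)=2E$ and $V(x_0)=E$. These three points are comparable to $k^{-M}$.

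On $[x_0,x_1]$, the quantity $|f'|^2+(E-V)|f|^2$ has derivative $-V'|f|^2\ge0$. By \eqref{eq:jost} we obtain $|f'|\lesssim k^{1/2}$ there, and hence $|f|\lesssim k^{-M}$.

On $[R_0,x_0]$ we have $|f|''=(V-E)|f|+|f|^{-3}$. So $|f|$ is convex, and $|f|\le F_*:=|f(R_0)|+Ck^{-M}$. Given $j\ge3$, choose $R_j\ge R_0$ such that $V/2\ge j(j+1)x^{-2}$ for $x\ge R_j$. The maximum principle gives
\[
|f(x)|\le F_*\big((R_j/x)^j+(x/x_2)^{j+1}\big),\qquad R_j\le x\le x_2 .
\]
Thus $|f|\lesssim F_*x_2^{-j/2}$ on $[\sqrt{x_2},\sqrt{x_2}+1]$. By the differential equation, $f'$ obeys the same bound there. Since $|f||f'|\ge1$, we get $F_*\gtrsim x_2^{j/2}$. For small $k$ this implies $|f(R_0)|\ge F_*/2\gtrsim k^{-Mj/2}$, which is the claim about $\mathcal T_+$.

It follows that $g$ is smaller than any power of $k$ at $\sqrt{x_2}$ and on $[x_0,x_1]$. By convexity, this holds on all of $[\sqrt{x_2},x_1]$. On $[R_0,x_2]$ we have $V-E\ge2x^{-2}$, so
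\begin{equation}\label{eq:gdecay}
|g(x)|\le R_0/x+|g(x_2)| .
\end{equation}
Therefore $\int_{R_0}^{x_1}|g|^2\lesssim1$. The identity $(f\partial_Ef'-f'\partial_Ef)'=-f^2$ and \eqref{eq:jost} now give
\[
\partial_Eg'(R_0)=\int_{R_0}^{x_1}g^2\,dx+O(k^{-2}\mathcal T_+)=O(1).
\]
Since $g(R_0)=1$, the Lipschitz bounds follow, on any fixed interval.

At $E=0$ the limits of $g_\pm$ solve $Hg=0$, and by \eqref{eq:gdecay} they are square integrable at $\pm\infty$. They are linearly independent by (V3).
\end{proof}

\begin{prop}[Local decay]\label{prop:localdecay}
$\displaystyle\int_\R\jb{t}^2\,\|\one_Ie^{-itH}\one_I\|_{L^2\to L^2}^2\,dt<\infty$.
\end{prop}

\begin{proof}
By (V3), $H$ has no spectral mass in $(-\infty,0]$. On $(0,\infty)$ the resolvent kernel has continuous boundary values. Stone's formula therefore shows that $\one_Ie^{-itH}\one_I$ is the Fourier transform in $E$ of the kernel $\pi^{-1}\one_{E>0}\im G(x,y;E)$ on $I\times I$.

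By Lemma \ref{lem:tunnel}, $\partial_EG$ is bounded for small $E>0$. By \eqref{eq:jump}, $\im G\to0$ as $E\to0$, so the density has no jump at the threshold.

For $k$ bounded away from zero, $x_1$ is bounded. Gronwall's inequality and \eqref{eq:jost} then give, on $I$,
\[
k|f_\pm|+|f_\pm'|\lesssim k^{1/2},\qquad k|\partial_Ef_\pm|+|\partial_Ef_\pm'|\lesssim k^{-1/2}.
\]
Together with \eqref{eq:wronsk}, this yields $|\partial_EG|\lesssim E^{-1}$.

Hence the distributional $E$-derivative of the density belongs to $L^2(\R\times I\times I)$. By Plancherel's theorem, $t\,\one_Ie^{-itH}\one_I$ is square integrable in the Hilbert--Schmidt norm. Unitarity handles $|t|\le1$.
\end{proof}

\section{The phase and the adapted norm}\label{sec:norm}

In Sections \ref{sec:norm} and \ref{sec:linear}, $t\ge1$. Let $\Lambda\ge2R_0$ be a large constant. Take smooth cutoffs $\chi_1,\chi_2$, depending only on $x/(\Lambda X)$, such that
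\[
\chi_1^2+\chi_2^2=1,\qquad \chi_1=1\ \text{ for }|x|\le\Lambda X,\qquad \chi_1=0\ \text{ for }|x|\ge2\Lambda X .
\]
Set $V_j=\chi_j^2V$. Denote integration along rays by
\[
\mathcal If(t,x)=\int_1^tf(s,xs/t)\,ds .
\]
Define $\sigma_0=0$ and $\sigma_{j+1}=-\mathcal I\big(V_2+(\partial_x\sigma_j)^2\big)$. With $\sigma=\sigma_{n-1}$, put
\begin{equation}\label{eq:phases}
S=\frac{x^2}{4t}+\sigma,\qquad r=S_t+S_x^2+V_2,\qquad \Psi=S-\mathcal Ir=\frac{x^2}{4t}+\sigma_n .
\end{equation}
The next lemma is proved in Appendix \ref{app:phase}.

\begin{lemma}\label{lem:phase}
The functions $\sigma$ and $r$ vanish for $|x|\le\Lambda X$. With constants independent of $\Lambda$,
\[
|\partial_x^l\sigma|\le C_l\,\kappa|x|^{1-l}\quad(l\ge0),\qquad t^2|r_x|\le C(t/|x|)^M .
\]
\end{lemma}

In particular $|2tS_x-x|\le C|x|/\Lambda$ and $t|\sigma_{xx}|\le C/\Lambda$. We always take $\Lambda$ so large that $|S_x|\approx|x|/t$.

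The weights and the norm are defined by
\[
\zeta=\frac t{\sqrt{X^2+x^2}},\qquad m_0=\zeta+\zeta^M,\qquad m=m_0+t\rho\,\one_{|x|\le X},
\]
\begin{equation}\label{eq:norm}
N_t(f)=t\|(\partial_x-iS_x)f\|+\|mf\| .
\end{equation}
By \eqref{eq:scales}, $\zeta^M=X\jb{x/X}^{-M}$. Direct differentiation gives
\begin{equation}\label{eq:m0}
m_0\le2X,\qquad |x\partial_xm_0|\le Mm_0,\qquad |(t\partial_t+x\partial_x)m_0|\le M\jb{x/X}^{-2}m_0 .
\end{equation}

The norm controls pointwise values. On the interval of length $\jb{x}$ centered at $x$, the weight $m$ is comparable to $m(t,x)$. Sobolev's inequality for $e^{-iS}f$ on this interval gives
\[
|f(x)|^2\lesssim N_t(f)^2\Big(\frac1{tm}+\frac1{\jb{x}m^2}\Big).
\]
Since $m\gtrsim t/\jb{x}$, we conclude that
\begin{equation}\label{eq:pointwise}
t^{1/2}|f(x)|\lesssim m(t,x)^{-1/2}N_t(f).
\end{equation}

\section{The linear flow in the adapted norm}\label{sec:linear}

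This section is devoted to the following estimate.

\begin{theorem}\label{thm:linear}
For every $\delta\in(0,\frac12)$ there are $\Lambda$ and $C$ such that
\[
N_t\big(e^{-i(t-s)H}F\big)\le C(t/s)^\delta N_s(F),\qquad 1\le s\le t,\quad F\in\Sigma .
\]
\end{theorem}

The flow preserves the Schwartz class, so by density we may assume that $F$ is a Schwartz function. We shall use the identity
\begin{equation}\label{eq:agmon}
\jb{af,H(af)}=\re\jb{a^2f,Hf}+\|a'f\|^2
\end{equation}
for real weights $a$. We also need the following bounds, which are proved in Appendix \ref{app:elliptic}.

\begin{lemma}\label{lem:elliptic}
There is $c_0\in(0,\frac12]$ such that
\begin{equation}\label{eq:coercive}
\jb{f,Hf}\ge c_0\big(\|f'\|^2+\|\rho f\|^2\big).
\end{equation}
Moreover, for all integers $j,l\ge0$,
\begin{equation}\label{eq:elliptic}
\|\rho^jf^{(l)}\|\lesssim\|H^{(j+l)/2}f\| .
\end{equation}
\end{lemma}

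To cut the spectrum at wave number $k$, we use $\Theta_k=(1+H/k^2)^{-n}$. Below, $K\ge2(M+1)$ is a constant, and dependence on $K$ is always indicated.

\subsection{Low energy estimate}

\begin{lemma}\label{lem:low}
If $0<k\le K\kappa(s)$, then $\|\Theta_kF\|\le C_K\,k^MN_s(F)$.
\end{lemma}

\begin{proof}
All time-dependent objects in this proof are evaluated at time $s$. By duality it suffices to bound $\jb{F,f}$, where $f=\Theta_kg$ and $\|g\|=1$. By \eqref{eq:elliptic} and H\"older's inequality,
\begin{equation}\label{eq:fbounds}
\|\rho^\alpha f^{(l)}\|\lesssim k^{\alpha+l}\qquad\text{for real }\alpha\ge0\text{ with }\alpha+l\le2n .
\end{equation}
On the support of $\chi_1$ we have $m\gtrsim X\gtrsim\jb{x}=\rho^{-M}$. Hence
\[
|\jb{F,\chi_1^2f}|\lesssim\|mF\|\,\|\rho^Mf\|\lesssim k^MN_s(F).
\]

In the outer region we integrate by parts. Put
\[
f_0=\chi_2^2f,\qquad \psi_j=if_j/S_x,\qquad f_{j+1}=-\psi_j' .
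\]
Then $f_j=(\partial_x-iS_x)\psi_j+f_{j+1}$, and therefore
\[
|\jb{F,f_0}|\le N_s(F)\Big(\sum_{j=0}^{n-1}s^{-1}\|\psi_j\|+\|f_n/m\|\Big).
\]
By Lemma \ref{lem:phase}, $|\partial_x^l(1/S_x)|\lesssim s|x|^{-1-l}$. The functions $f_j$ are supported in $|x|\ge X$, where $|x|^{-1}\lesssim\rho$. By induction,
\[
|f_j|\lesssim(s/|x|)^j\sum_{l\le j}\rho^{j-l}|f^{(l)}| .
\]
In the same region $s/|x|\le\kappa^{-1}$ and $m\gtrsim(s/|x|)^M$. So \eqref{eq:fbounds} gives
\begin{align*}
s^{-1}\|\psi_j\|&\lesssim\kappa^{-j}\sum_{l\le j}\|\rho^{M+j-l}f^{(l)}\|\lesssim(k/\kappa)^jk^M,\\
\|f_n/m\|&\lesssim\kappa^{M-n}\sum_{l\le n}\|\rho^{n-l}f^{(l)}\|\lesssim(k/\kappa)^{n-M}k^M .
\end{align*}
Since $k/\kappa\le K$ and $n\ge M$, the lemma follows.
\end{proof}

\subsection{High energy estimate}

\begin{lemma}\label{lem:high}
Let $k=K\kappa(t)$ and $a=\jb{x/X}^{-M-1}$. Then
\[
X\|a(1-\Theta_k)u\|\lesssim K^{-1}N_t(u).
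\]
\end{lemma}

\begin{proof}
This is a weighted resolvent estimate of Combes--Thomas type \cite{CT}. Write
\[
(1-\Theta_k)u=\sum_{j=0}^{n-1}(1+H/k^2)^{-j}f,\qquad (H+k^2)f=Hu .
\]
Since $\kappa X\ge1$, we have $|a'|\le ka/2$. By \eqref{eq:agmon} and $H\ge0$, it follows that $\|a(1+H/k^2)^{-1}g\|\le\frac43\|ag\|$ for every $g$. So it suffices to estimate $af$.

Test the equation for $f$ against $a^2f$. By \eqref{eq:agmon} and \eqref{eq:coercive},
\begin{align*}
c_0\big(\|(af)'\|^2+\|\rho af\|^2\big)+\tfrac34k^2\|af\|^2
&\le\Big|\int\big((a^2\bar f)'u'+Va^2\bar fu\big)dx\Big|\\
&\lesssim\big(\|(af)'\|+\|\rho af\|+k\|af\|\big)\big(\|au'\|+\|a\rho u\|\big).
\end{align*}
Thus $k\|af\|\lesssim\|au'\|+\|a\rho u\|$. Finally $ta(|S_x|+\rho)\lesssim m$, so the right side is $O(N_t(u)/t)$. Since $kt=KX$, this is the claim.
\end{proof}

Now let $u(t)=e^{-i(t-s)H}F$ and $k=K\kappa(t)$. Then $\|\Theta_ku(t)\|=\|\Theta_kF\|$, $k\le K\kappa(s)$, and $k^M=K^M/X(t)$. The two lemmas give, for every $L\ge1$,
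\begin{equation}\label{eq:interior}
X\|u(t)\|_{L^2(|x|\le LX)}\le C_LK^{-1}N_t(u(t))+C_KN_s(F).
\end{equation}

\subsection{The energy inequality}
We take $c_0$ in \eqref{eq:coercive} to be valid for both $V$ and $U$, and set $\delta_0=c_0\delta/14$. Large constants will be fixed in the order $\Lambda,A,B,L,K$. In this subsection $C$ is independent of all five, while $C'$ may depend on the first four.

Choose a real $b\in C_c^\infty(\R)$ with $b(y)=Ay$ for $|y|\le\Lambda$ and $b'\ge-\delta_0$ everywhere. Define
\[
P=S_x+\kappa\,b(x/X),\qquad D=\partial_x-iP,\qquad \Phi=t^2V_1+B^2m_0^2,
\]
\[
Q(t)=t^2\|Du\|^2+\int\Phi|u|^2dx .
\]

\begin{prop}\label{prop:energy}
The constants can be chosen so that $Q(t)\approx N_t(u(t))^2$ and
\begin{equation}\label{eq:energy}
tQ'(t)\le\delta\,Q(t)+C'C_K^2N_s(F)^2+C't^2\|\one_Iu(t)\|^2 .
\end{equation}
If $xV'\le0$ on all of $\R$, the last term may be omitted.
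\end{prop}

\begin{proof}
\emph{Coercivity.} Let $g=e^{-i\int_0^xP}u$ and $\Xi=(\chi_1')^2+(\chi_2')^2$. Then
\[
\|g'\|^2=\|(\chi_1g)'\|^2+\|(\chi_2g)'\|^2-\int\Xi|g|^2,\qquad t^2\Xi\le Cm_0^2 .
\]
Apply \eqref{eq:coercive} to $\chi_1g$. For large $B$ we obtain
\begin{equation}\label{eq:Qlower}
Q\ge c_0\big(t^2\|Du\|^2+t^2\|\rho\chi_1u\|^2+B^2\|m_0u\|^2\big).
\end{equation}
Also $t|P-S_x|\le C'm_0$ and $t^2|V_1|\le C'm^2$. Hence $Q\approx N_t(u)^2$, with constants independent of $K$.

\emph{The identity.} Put $e=P_t+2PP_x+V'$. Commuting $D$ with the equation gives
\[
(i\partial_t-H)Du=eu-iP_{xx}u-2iP_xDu .
\]
Together with local conservation of mass, this yields
\begin{equation}\label{eq:identity}
tQ'=\int\Big(2t^2(1-2tP_x)|Du|^2+2t\,Z_1\im(\bar uDu)+Z_2|u|^2\Big)dx,
\end{equation}
where
\[
Z_1=\Phi_x-t^2e,\qquad Z_2=t(\Phi_t+2P\Phi_x)+t^3P_{xxx}.
\]
By \eqref{eq:phases}, $e=\partial_x(V_1+r)+e_b$, where $e_b$ collects the terms containing $b$. The function $e_b$ is supported where $x/X\in\operatorname{supp}b$, and $t^2|e_b|\le C'X$. The large term $t^2\partial_xV_1$ cancels in $Z_1$:
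\[
Z_1=2B^2m_0\,\partial_xm_0-t^2r_x-t^2e_b .
\]

\emph{The first term.} For large $\Lambda$,
\[
1-2tP_x=-2t\sigma_{xx}-2b'(x/X)\le3\delta_0 .
\]
For $|x|\le\Lambda X$ this expression equals $-2A$.

\emph{The region $|x|\ge LX$.} Take $L$ so large that $V_1$ and $b(x/X)$ vanish here. Lemma \ref{lem:phase} gives $t^2|r_x|\le Cm_0$ and $t^3|P_{xxx}|\le C(t/x)^2\le Cm_0^2$. Using \eqref{eq:m0}, we find
\[
|Z_1|\le C\Big(\frac BL+\frac1B\Big)Bm_0,\qquad
|Z_2|\le C\Big(\frac1{L^2}+\frac1\Lambda+\frac1{B^2}\Big)B^2m_0^2 .
\]
Our order of choices allows us to arrange $|Z_1|\le\delta_0Bm_0$ and $|Z_2|\le\delta_0B^2m_0^2$.

\emph{The region $|x|\le LX$.} By \eqref{eq:scales} and \eqref{eq:m0},
\[
|Z_1|\le C'X,\qquad Z_2\le C'X^2+t^2\big(2V+(1+2A)xV'\big)\one_{|x|\le\Lambda X}.
\]
Here we used $t^2/X^2\le X^2$ for the term $t^3P_{xxx}$, and $t^2|x|^{-\mu}\le X^2$ where $\chi_1$ varies. By (V1) and (V2), for large $A$ the factor $2V+(1+2A)xV'$ is negative outside $I$.

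Insert these bounds in \eqref{eq:identity} and use the Cauchy--Schwarz inequality on the middle term. We get
\[
tQ'\le7\delta_0\big(t^2\|Du\|^2+B^2\|m_0u\|^2\big)+C'X^2\|u\|^2_{L^2(|x|\le LX)}+t^2\,\mathcal C,
\]
where
\[
\mathcal C=\int_{|x|\le2R_0}\Big(-4A|Du|^2+\big(2V+(1+2A)xV'\big)|u|^2\Big)dx .
\]
By \eqref{eq:Qlower}, the first term is at most $\delta Q/2$. By \eqref{eq:interior} with $K$ large, the second is at most $\delta Q/2+C'C_K^2N_s(F)^2$. Since $\mathcal C\le C'\|\one_Iu\|^2$, this proves \eqref{eq:energy}.

Finally, $|\partial_x|u||\le|Du|$, so Poincar\'e's inequality gives
\[
\int_{|x|\le2R_0}|u|^2\le C\int_{|x|\le2R_0}|Du|^2+C\int_{R_0\le|x|\le2R_0}|u|^2 .
\]
If $xV'\le0$ everywhere, this inequality and (V2) imply $\mathcal C\le0$ for large $A$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:linear}}
Fix $\Lambda$ large enough for both $U$ and $V$. The two potentials agree on the support of $\chi_2$, so they define the same norm $N_t$.

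Let $u^0(t)=e^{-i(t-s)(-\partial_x^2+U)}F$. Apply Proposition \ref{prop:energy} to $U$, omitting the last term. Gronwall's inequality gives $N_t(u^0(t))\lesssim(t/s)^{\delta/2}N_s(F)$. Since $m\gtrsim t$ on $I$, it follows that
\begin{equation}\label{eq:coredecay}
\int_s^\infty t^{1-2\delta}\|\one_Iu^0(t)\|^2dt\lesssim s^{-2\delta}N_s(F)^2 .
\end{equation}

The difference $V-U$ is supported in $I$, and
\[
\one_Iu(t)=\one_Iu^0(t)-i\int_s^t\one_Ie^{-i(t-t')H}\one_I\,(V-U)u^0(t')\,dt' .
\]
By Proposition \ref{prop:localdecay} and the Cauchy--Schwarz inequality, $\jb{t}^{1/2-\delta}\|\one_Ie^{-itH}\one_I\|_{L^2\to L^2}$ is integrable. Moreover $t\le2t'\jb{t-t'}$ for $1\le t'\le t$. Young's inequality therefore shows that \eqref{eq:coredecay} also holds for $u$.

Now apply Proposition \ref{prop:energy} to $V$:
\[
\frac d{dt}\big(t^{-2\delta}Q\big)\lesssim t^{-1-2\delta}N_s(F)^2+t^{1-2\delta}\|\one_Iu\|^2 .
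\]
Integration from $s$ to $t$ gives $Q(t)\lesssim(t/s)^{2\delta}N_s(F)^2$, which is the theorem. \qed

\section{Proof of Theorem \ref{thm:main}, the main theorem}\label{sec:main}

The local theory gives $\|u(t)\|_\Sigma\lesssim\eps$ for $0\le t\le1$, uniformly in $h$. We treat the intervals $[1,h^{-2}]$ and $[h^{-2},\infty)$ in turn.

In both we use the following form of testing by wave packets \cite{IT}. Fix a nonnegative $\phi\in C_c^\infty(-1,1)$ with integral $1$. For a width $\ell=t^\vartheta$ with $\frac12\le\vartheta<1$, write
\[
[g](t,v)=\int g(t,vt+\ell y)\,\phi(y)\,dy .
\]

\begin{lemma}\label{lem:packet}
Let $S$ be any smooth real phase with $|2S_x-x/t|\lesssim\ell/t$. Suppose that $|w|\le1$ and
\begin{equation}\label{eq:w}
i(w_t+2S_xw_x)+w_{xx}=\lambda t^{-1}|w|^2w+F .
\end{equation}
Put $\gamma=[w]$ and $\mathcal E=\ell^{1/2}\|w_x\|$. Then $|w(t,x)-\gamma(t,v)|\lesssim\mathcal E$ for $|x-vt|\le\ell$, and
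\[
\big|i\partial_t\gamma-\lambda t^{-1}|\gamma|^2\gamma-[F]\big|\lesssim\mathcal E/t .
\]
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality gives the first claim, and also $[|w_x|]\lesssim\mathcal E/\ell$. On the packet, $v+\dot\ell y-2S_x=O(\ell/t)$. Hence $\partial_t\gamma=[w_t+2S_xw_x]+O(\mathcal E/t)$. One integration by parts gives $|[w_{xx}]|\lesssim\mathcal E/\ell^2\le\mathcal E/t$. Finally $[|w|^2w]=|\gamma|^2\gamma+O(\mathcal E)$, by the first claim.
\end{proof}

\subsection{Before the transition}
Let $J=x+2it\partial_x$.

\begin{prop}[$h$-independent estimate]\label{prop:early}
For $1\le t\le h^{-2}$ (for all $t\ge1$ if $h=0$),
\[
t^{1/2}\|u(t)\|_{L^\infty}+t^{-1/4}\|Ju(t)\|\lesssim\eps .
\]
\end{prop}

\begin{proof}
Let $Y(t)=\sup_{1\le s\le t}s^{1/2}\|u(s)\|_{L^\infty}$. By continuity we may assume $Y\le\eps^{1/2}$, provided we deduce $Y\lesssim\eps$. We have
\[
(i\partial_t-H_h)Ju=2ith^3V'(hx)u+\lambda\big(2|u|^2Ju-u^2\overline{Ju}\big).
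\]
Since $V'\in L^2$, this gives $\frac d{dt}\|Ju\|\le\frac1{8t}\|Ju\|+Ch^{5/2}t^{1/2}Y$ for small $\eps$. Using $h^2t\le1$, we obtain
\begin{equation}\label{eq:Jearly}
t^{-1/4}\|Ju(t)\|\lesssim\eps\,t^{-1/8}+h^2\int_1^t(s/t)^{1/8}\,Y(s)\,ds .
\end{equation}

The function $w=t^{1/2}e^{-ix^2/4t}u$ solves \eqref{eq:w} with the phase $x^2/4t$ and $F=h^2V(hx)w$. Take $\ell=t^{1/2}$, so that $\mathcal E=\frac12t^{-1/4}\|Ju\|$. Lemma \ref{lem:packet} gives $\partial_t|\gamma|\lesssim\mathcal E/t+h^2Y$. By \eqref{eq:Jearly},
\[
Y(t)\lesssim\eps+\sup_{[1,t]}\mathcal E+\int_1^t\Big(\frac{\mathcal E}s+h^2Y\Big)ds\lesssim\eps+h^2\int_1^tY(s)\,ds .
\]
Gronwall's inequality yields $Y\lesssim\eps$ for $h^2t\le1$. The bound on $Ju$ then follows from \eqref{eq:Jearly}.
\end{proof}

This proves \eqref{eq:decay} and \eqref{eq:local} for $h^2t\le1$.

\subsection{After the transition}\label{sec:late}
Let $h>0$, and fix $\Lambda$ from Theorem \ref{thm:linear} with $\delta/2$ in place of $\delta$. The function
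\[
\tilde u(t,x)=h^{-1}u(h^{-2}t,h^{-1}x)
\]
solves the equation in \eqref{eq:nls} with $h=1$. By Proposition \ref{prop:early}, $\|\tilde u(1)\|_{L^\infty}+\|J\tilde u(1)\|\lesssim\eps$. At $t=1$ we have $S=x^2/4$ and $m\lesssim\jb{x}^{-1}\in L^2$. Hence $N_1(\tilde u(1))\lesssim\eps$, even though the mass of $\tilde u$ may be large.

\begin{prop}[Estimate on the time scale $h^{-2}$]\label{prop:late}
For all $t\ge1$,
\[
t^{1/2}\|\tilde u(t)\|_{L^\infty}+t^{-\delta}N_t(\tilde u(t))\lesssim\eps .
\]
\end{prop}

\begin{proof}
Put $w=t^{1/2}e^{-iS}\tilde u$ and $N(t)=N_t(\tilde u(t))$. As before, we assume $|w|\le\eps^{1/2}$ and deduce $|w|\lesssim\eps$. Duhamel's formula, Theorem \ref{thm:linear} and \eqref{eq:algebra} give
\[
N(t)\lesssim\eps\,t^{\delta/2}+\eps\int_1^t(t/s)^{\delta/2}N(s)\,\frac{ds}s .
\]
For small $\eps$, Gronwall's inequality yields $N(t)\lesssim\eps t^\delta$.

For $|x|\le4\Lambda X$ we have $m\gtrsim X\ge\kappa^{-1}$. So \eqref{eq:pointwise} gives
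\begin{equation}\label{eq:inner}
|w(t,x)|\lesssim\kappa^{1/2}N(t)\lesssim\eps\,t^{\delta-\beta},\qquad |x|\le4\Lambda X .
\end{equation}

Outside this region we use Lemma \ref{lem:packet} with $\ell=X$, which is allowed because $|\sigma_x|\lesssim\kappa$. Here
\[
F=(r+V_1-i\sigma_{xx})w,\qquad \mathcal E\le\kappa^{1/2}N(t).
\]
For $v\ne0$, let $t_v$ be the first time $t\ge1$ at which $|v|t\ge3\Lambda X(t)$. For $t\ge t_v$ the packet lies in $|x|\ge2\Lambda X$, so $V_1$ vanishes on it. By Lemma \ref{lem:phase}, on the packet
\[
|r(t,x)-r(t,vt)|+|\sigma_{xx}|\lesssim\kappa\,m/t .
\]
Also $[m|w|]\lesssim X^{-1/2}\|mw\|\le\kappa^{-1/2}N(t)$. Therefore
\begin{equation}\label{eq:ode}
i\partial_t\gamma=\Big(r(t,vt)+\frac\lambda t|\gamma|^2\Big)\gamma+O\big(\eps\,t^{-1+\delta-\beta}\big),\qquad t\ge t_v .
\end{equation}

The coefficient of $\gamma$ is real, and the error is integrable since $\delta<\beta$. If $t_v=1$, then $|\gamma(t_v,v)|\le\|\tilde u(1)\|_{L^\infty}\lesssim\eps$. If $t_v>1$, then $|\gamma(t_v,v)|\lesssim\eps t_v^{\delta-\beta}$ by \eqref{eq:inner}. In both cases $|w(t,vt)|\le|\gamma|+C\mathcal E\lesssim\eps$ for $t\ge t_v$. Together with \eqref{eq:inner}, this covers all $x$.
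\end{proof}

Since $m\gtrsim t/\jb{x}$, the bound \eqref{eq:pointwise} also gives $|\tilde u(t,x)|\lesssim\eps\,t^{-1+\delta}\jb{x}^{1/2}$. Returning to $u(t,x)=h\tilde u(h^2t,hx)$, we obtain \eqref{eq:decay} and \eqref{eq:local} for $h^2t\ge1$. This completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Proof of Theorem \ref{thm:scat}}\label{sec:scatproof}
We keep the notation of Section \ref{sec:late}. Multiplying $\gamma$ by $e^{i\mathcal Ir(t,vt)}$ removes $r$ from \eqref{eq:ode}. By that equation, $|\gamma|$ tends to a limit $a(v)$ at the rate $\eps t^{\delta-\beta}$. Consequently the derivative of $\gamma\,e^{i\mathcal Ir+i\lambda a^2\log t}$ is $O(\eps t^{-1+\delta-\beta})$. Let $\tilde W(v)$ be the limit of this product, and put $\tilde W(0)=0$. Then $|\tilde W|=a\lesssim\eps$, and for $t\ge t_v$
\begin{equation}\label{eq:wlimit}
\Big|w(t,vt)-\tilde W(v)\,e^{-i\mathcal Ir(t,vt)-i\lambda|\tilde W(v)|^2\log t}\Big|\lesssim\eps\,t^{\delta-\beta}.
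\end{equation}
If $1\le t<t_v$, then $|\tilde W(v)|\lesssim\eps t_v^{\delta-\beta}\le\eps t^{\delta-\beta}$. In view of \eqref{eq:inner}, estimate \eqref{eq:wlimit} therefore holds for all $t\ge1$ and $v\in\R$. Setting $W(v)=\tilde W(v/h)$ gives \eqref{eq:asym} with the stated $L^\infty$ error.

For a fixed solution we have $\|x\tilde u(t)\|=O(t)$. Hence $\int_{|v|>R}|w(t,vt)|^2dv=O(R^{-2})$, uniformly in $t$. Fatou's lemma gives the same bound for $\tilde W$. Together with \eqref{eq:wlimit}, this proves $W\in L^2$ and $\|\mathcal R(t)\|\to0$.

For $0<|v|\le1$, choose $t$ with $\kappa(t)=|v|^M$. Then $|v|t\ge X$, so $m(t,vt)\gtrsim|v|^{-M}=t^{2\beta}$. By \eqref{eq:pointwise} and \eqref{eq:wlimit},
\[
|\tilde W(v)|\lesssim\eps\,t^{\delta-\beta}=\eps\,|v|^{(1-\delta/\beta)/\mu}.
\]
This is \eqref{eq:W}. \qed

\smallskip
In the Coulomb case $n=2$, so $\Psi=x^2/4t-\mathcal IV_2-\mathcal I\big((\partial_x\sigma_1)^2\big)$. By \eqref{eq:rayint} below with $\alpha=3/4$, we have $(\partial_x\sigma_1)^2=O(t^{-3/2})$ along each ray $x=vt$ with $v\neq0$. Hence $\Psi(t,vt)-v^2t/4+(Z/|v|)\log t$ has a limit. Absorbing this limit into the phase of $W$ and using dominated convergence proves Remark \ref{rem:coulomb}.

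\appendix

\section{Proof of Lemma \ref{lem:phase}}\label{app:phase}

Let $\omega=(X/|x|)^{M+1}=t^M/|x|^{M+1}$. Then
\[
|x|^{-\mu}=\omega^\mu(x/t)^2,\qquad \omega(s,xs/t)=(t/s)\,\omega(t,x).
\]
Let $\mathcal S^\alpha$ be the class of smooth functions which vanish for $|x|\le\Lambda X$ and satisfy
\[
|\partial_x^lf|\le C_l\,\omega^\alpha(x/t)^2|x|^{-l}\qquad(l\ge0),
\]
with constants independent of $\Lambda$. Since $\omega\le1$ on the support and $1/n\le\mu$, we have $V_2\in\mathcal S^\mu\subset\mathcal S^{1/n}$.

The support condition is preserved by $\mathcal I$, because $\kappa$ is decreasing. Differentiating under the integral and using $\int_0^t(t/s)^\alpha ds=t/(1-\alpha)$, we find
\begin{equation}\label{eq:rayint}
\mathcal I(\mathcal S^\alpha)\subset t\,\mathcal S^\alpha\qquad(0<\alpha<1).
\end{equation}
Also, if $f\in t\,\mathcal S^\alpha$ and $g\in t\,\mathcal S^{\alpha'}$, then $f_xg_x\in\mathcal S^{\alpha+\alpha'}$. Now
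\[
\sigma_{j+1}-\sigma_j=-\mathcal I\big(\partial_x(\sigma_j-\sigma_{j-1})\,\partial_x(\sigma_j+\sigma_{j-1})\big).
\]
By induction, $\sigma_j-\sigma_{j-1}\in t\,\mathcal S^{j/n}$ for $1\le j\le n-1$. In particular $\sigma\in t\,\mathcal S^{1/n}$. Since $n\le M+1$, we have $\omega^{1/n}\le X/|x|$ on the support, and the bound on $\sigma$ follows.

Finally, $(\partial_t+\frac xt\partial_x)\mathcal If=f$. Therefore
\[
r=(\partial_x\sigma_{n-1})^2-(\partial_x\sigma_{n-2})^2\in\mathcal S^1,
\]
and $t^2|r_x|\le C\omega|x|=C(t/|x|)^M$. This formula for $r$ also gives the last equality in \eqref{eq:phases}. \qed

\section{Proof of Lemma \ref{lem:elliptic}}\label{app:elliptic}

Let $\mathcal H$ be the completion of $C_c^\infty(\R)$ in the norm $(\|f'\|^2+\int U|f|^2)^{1/2}$, and note that $U\approx\rho^2$. On $\mathcal H$, the quadratic form of $H$ is nonnegative by (V3). It is the identity plus a compact form, since $V-U$ has compact support.

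If \eqref{eq:coercive} failed, this form would have a real null vector $f\ne0$, and $f''=Vf$. For $x\ge R_0$ we would have $|f|''\ge2x^{-2}|f|$ in the sense of distributions. Thus $|f|$ is convex there, and it is bounded because $f'\in L^2$. Comparing with $|f(R_0)|R_0/x+\eta x^2$ and letting $\eta\to0$ gives $|f|\lesssim1/x$. The same argument applies at $-\infty$. So $f\in L^2$, contradicting (V3).

For \eqref{eq:elliptic}, write $\|f\|_{(\alpha)}=\sum_{j+l=\alpha}\|\rho^jf^{(l)}\|$. The case $\alpha=0$ is trivial, and the case $\alpha=1$ is \eqref{eq:coercive}. It therefore suffices to prove
\[
\|f\|_{(\alpha+2)}\lesssim\|Hf\|_{(\alpha)} .
\]
Take $a=(R^2+x^2)^{-(\alpha+1)\mu/4}\approx\rho^{\alpha+1}$. Since $\mu<2$, we can fix $R$ so large that $|a'|^2\le\frac{c_0}2\rho^2a^2$. Then \eqref{eq:agmon} and \eqref{eq:coercive} give
\[
\|(af)'\|^2+\|\rho af\|^2\lesssim\|\rho af\|\,\|\rho^{-1}aHf\| .
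\]
This bounds the terms of $\|f\|_{(\alpha+2)}$ with $l\le1$ by $\|\rho^\alpha Hf\|$. The terms with $l\ge2$ follow by induction on $l$, using $f^{(l)}=(Vf-Hf)^{(l-2)}$ and $|V^{(j)}|\lesssim\rho^{2+j}$. \qed

\end{document}
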